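\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\title{Words of linear complexity in algebraic bases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\hh}{\hat{h}}
\newcommand{\oR}{\overline{R}}

\begin{document}
\begin{abstract}
An infinite word has linear complexity if it has $O(n)$ factors of length~$n$.
We read such a word as a sequence of algebraic digits in an algebraic base of modulus greater than one.
We prove that the resulting number is transcendental or lies in the field generated by the base and the digits, and we determine when the second case occurs.
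We also prove that transcendental numbers obtained in this way from multiplicatively independent bases are algebraically independent.
In particular, no irrational number has linear complexity both in base~$2$ and in base~$3$.
For proper $S$-adic words, the transcendence criterion reduces to a condition on letters.
Every non-constant dendric word gives a transcendental number in every algebraic base.
\end{abstract}

\maketitle

\section{Introduction}
The digits of an algebraic irrational number are expected to look random, and so are the digits of any irrational number in at least one of two multiplicatively independent bases.
A~basic test is the growth of the complexity $p(n)$, the number of distinct blocks of $n$ consecutive digits.
Following work of Ferenczi and Mauduit~\cite{FM97}, Adamczewski and Bugeaud~\cite{AB07a} proved that $p(n)/n \to \infty$ for an algebraic irrational number in an integer base.
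Their method extends to Pisot and Salem bases.
In other algebraic bases, it needs repetitions whose exponent is large in terms of the base~\cite{AB07b}, and it has remained open whether low complexity alone is sufficient.
For two bases, a conjecture of Furstenberg~\cite{Fur70} predicts that one of the two complexities $p, p'$ of an irrational number grows exponentially.
To our knowledge, the best bound valid for all irrational numbers is $p(n) + p'(n) - 2n \to \infty$, due to Bugeaud and Kim~\cite{BK17}; it does not exclude that both complexities are linear.

More is known for particular families of words.
By Mahler's method, Adamczewski and Faverjon treated automatic words in all algebraic bases~\cite{AF17} and proved the algebraic independence of irrational automatic numbers in independent bases~\cite{AF20}.
Transcendence in all algebraic bases holds for Sturmian words \cite{BL23,LOW22} and for fixed points of certain Pisot substitutions~\cite{KLOSW24}.
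Recently, Seo and Steiner~\cite{SS26} obtained it for dendric shifts with pure discrete spectrum, under conditions on the directive sequence.
We settle both problems for all words of linear complexity.
If $\liminf p(n)/n < \infty$, then the value of the word in an algebraic base is transcendental unless its tails take only finitely many values (Theorem~\ref{t:one}).
If $p(n) = O(n)$, then transcendental values in multiplicatively independent bases are algebraically independent (Corollary~\ref{c:independent}).
Thus $(p(n)+p'(n))/n$ is unbounded for every irrational number (Corollary~\ref{c:two}).
The results also cover morphic words of exponential growth.
They are not effective, and for three or more bases we assume joint independence, whereas pairwise independence is enough for automatic numbers in~\cite{AF20}.

Our use of factorisations resembles the way in which Poirier and Steiner~\cite{PS22} move balancedness between the levels of an $S$-adic language.
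A~count in $\sigma(y)$ is a linear combination of counts in~$y$, with coefficients that depend only on the substitution~$\sigma$, and properness turns a question on long factors into one on letters at a higher level.
We use the second step in Theorem~\ref{t:proper}; for the main theorems, we count the blocks of a factorisation with the position~$j$ weighted by~$\beta^{-j-1}$.
The number then becomes, at every scale, a combination of boundedly many algebraic numbers of controlled height, and the weighted letter counts are series in powers of~$\beta$.
The Diophantine ingredient is a lower bound for such combinations that does not depend on the number of terms of the series.
To prove it, we multiply one linear form by all monomials in a large box before applying the Subspace Theorem.
This device comes from the work of Bugeaud, Corvaja and Zannier~\cite{BCZ03} and Levin~\cite{Lev19} on greatest common divisors, and from the theory of moving targets~\cite{RV97}.
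The use of the Subspace Theorem for power series at points with unit coordinates is due to Corvaja and Zannier~\cite{CZ05}.

Section~\ref{sec:fact} provides the factorisations of words that we need, and Section~\ref{sec:sums} the estimates for power sums.
The main theorems are proved in Section~\ref{sec:main}.
In Section~\ref{sec:proper}, we apply them to proper $S$-adic words and to dendric words.

\section{Factorisations} \label{sec:fact}
Let $x = x_0 x_1 \cdots$ be an infinite word over a finite alphabet~$A$.
Its \emph{factors} are the words $x_{[i,j)} = x_i \cdots x_{j-1}$, and $p_x(n)$ is the number of factors of length~$n$.
The word has \emph{linear complexity} if $p_x(n) = O(n)$.
The length of a finite word~$w$ is written~$|w|$.
A~\emph{substitution} is a morphism of free monoids that maps letters to non-empty words.

A~\emph{base} is an algebraic number $\beta \in \CC$ with $|\beta| > 1$.
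Whenever we evaluate a word, its letters are algebraic numbers in~$\CC$.
The \emph{value} of~$x$ is
\[
[x]_\beta := \sum_{j\ge0} x_j\, \beta^{-j-1},
\]
and that of a finite word is the corresponding finite sum, so that $[uw]_\beta = [u]_\beta + \beta^{-|u|} [w]_\beta$.
The \emph{tail values} $\xi_j := [x_j x_{j+1} \cdots]_\beta$ are bounded and satisfy
\begin{equation} \label{e:tail}
\xi_{j+1} = \beta\, \xi_j - x_j.
\end{equation}

Let $\cH$ be an infinite set of positive integers.
We call $x$ \emph{decomposable along~$\cH$} if there are an integer~$d$ and a real sequence $\rho_J \to \infty$ with the following property.
For each $H \in \cH$, there are non-empty words $w_1, \dots, w_d$ of length at most~$dH$ and a factorisation
\begin{equation} \label{e:fact}
x = u_0 u_1 u_2 \cdots, \qquad |u_j| \le dH, \qquad |u_0 \cdots u_{J-1}| \ge \rho_J H \qquad (j, J \ge 0),
\end{equation}
where each $u_j$ is a possibly empty power of one of $w_1, \dots, w_d$.
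We call $x$ \emph{decomposable} if $\cH$ can be chosen to contain all large integers.
The following lemma uses the classical description of a word by the branching vertices of a Rauzy graph.

\begin{lemma} \label{l:linear}
If $\liminf p_x(n)/n < \infty$, then $x$ is decomposable along some infinite set.
If $x$ has linear complexity, then it is decomposable.
\end{lemma}

\begin{proof}
Let $C$ be an integer, and let $H \ge 2$ satisfy $p_x(H) \le CH$.
We construct \eqref{e:fact} with $d$ and $(\rho_J)$ depending only on~$C$.
There are at least $H/3$ integers~$m$ with $H/2 \le m < H$, so one of them satisfies $p_x(m{+}1) - p_x(m) \le 3C$.
Set $y_j = x_{[j,j+m)}$.
Among the factors of length~$m$, mark those with at least two extensions to the right, the factor~$y_0$, and one factor that occurs infinitely often.
At most $s := 3C+2$ factors are marked, and together they have at most $s+3C$ extensions to the right by a letter.
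Call a position~$j$ marked if $y_j$ is marked.

Let $i < j$ be consecutive marked positions.
An unmarked factor has a unique extension, so $x_{[i,j)}$ is determined by $y_i$ and~$x_{i+m}$.
Hence there are at most $s+3C$ such \emph{connecting words}.
The factors $y_i, \dots, y_{j-1}$ are distinct, since a repetition of an unmarked factor among them would prevent any later position from being marked.
Thus $j-i \le p_x(m) \le CH$.

Suppose next that $y_i = y_j$ and $0 < j-i \le m/2$.
Then $j-i$ is a period of~$y_i$, and it is a multiple of the least period by the theorem of Fine and Wilf.
Hence $x_{[i,j)}$ is a power of the \emph{root} of~$y_i$, i.e., of its prefix whose length is the least period.
We take for $w_1, \dots, w_d$ the connecting words and the roots of the marked factors, with repetitions so that $d = 2s+3C$.

Set $\tau_0 = 0$.
Given~$\tau_i$, let $\tau'_i$ be the last position in $[\tau_i, \tau_i + m/2]$ at which $y_{\tau_i}$ occurs, and let $\tau_{i+1}$ be the first marked position after~$\tau'_i$.
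Then $u_{2i} = x_{[\tau_i,\tau'_i)}$ is a power of a root, and $u_{2i+1} = x_{[\tau'_i,\tau_{i+1})}$ is a connecting word.
Two of the positions $\tau_i, \dots, \tau_{i+s}$ carry the same factor, and by construction their distance exceeds~$m/2$.
Therefore, $\tau_{i+s} \ge \tau_i + H/4$, and \eqref{e:fact} holds with $\rho_J = \lfloor J/(2s) \rfloor/4$.
\end{proof}

Let $\sigma$ be a substitution such that $\sigma(a)$ starts with the letter~$a$ and $|\sigma^n(a)| \asymp n^e \theta^n$ for some $e \ge 0$, $\theta > 1$.
A~letter-to-letter image of the fixed point $\lim_n \sigma^n(a)$ is called a \emph{morphic word of exponential growth}.
Its complexity is $O(n^2)$, see \cite[Section~10.4]{AS03}, but need not be linear.

\begin{lemma} \label{l:morphic}
Morphic words of exponential growth are decomposable.
\end{lemma}

\begin{proof}
It suffices to consider the fixed point~$y$.
Set $L_n = |\sigma^n(a)|$, and let $k$ be such that all letters of~$y$ occur in~$\sigma^k(a)$.
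For $L_n \le H < L_{n+1}$, take $u_j = \sigma^n(y_j)$.
These words belong to a set of bounded cardinality, and $|u_j| \le L_{n+k} = O(H)$.
For $J \ge L_i$, we have $|u_0 \cdots u_{J-1}| \ge L_{n+i} \ge c\, \theta^i H$, with $c > 0$ independent of $i$ and~$H$.
\end{proof}

\section{Power sums} \label{sec:sums}
Let $K \subset \CC$ be a number field.
We normalise its absolute values $|\cdot|_v$ so that the product formula holds, and we raise them to a common power so that the place~$v_0$ given by $K \subset \CC$ carries the usual modulus.
The \emph{height} of $a \in K$ is $h(a) = \sum_v \log^+ |a|_v$.
Let $V$ be a finite set of places containing the archimedean ones.
We call $a$ a \emph{$V$-integer} (resp.\ a \emph{$V$-unit}) if $|a|_v \le 1$ (resp.\ $|a|_v = 1$) for all $v \notin V$.
We use two classical results; see \cite[Sections~7.2 and~7.4]{BG06}.
\begin{itemize}
\item
\emph{Subspace Theorem.}
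For each $v \in V$, let $L_{v,1}, \dots, L_{v,N}$ be linearly independent linear forms on~$K^N$, and let $\varepsilon > 0$.
Then the vectors $\mathbf{a} = (a_1,\dots,a_N)$ of $V$-integers with $\prod_{v\in V} \prod_i |L_{v,i}(\mathbf{a})|_v < \exp(-\varepsilon \sum_i h(a_i))$ lie in finitely many proper subspaces of~$K^N$.
\item
\emph{Unit equation.}
For $c_1, \dots, c_N \in K^\times$, the equation $\sum_i c_i a_i = 0$ has, up to a common factor, finitely many solutions in $V$-units for which no proper non-empty subsum vanishes.
\end{itemize}

Fix a sequence of positive integers $H_n \to \infty$.
To avoid repeated extraction of subsequences, fix also a non-principal ultrafilter on the indices~$n$.
``Almost all~$n$'' and all limits in~$n$ refer to this ultrafilter, and we identify sequences that agree for almost all~$n$.
In particular, a sequence with finitely many values is constant.
For a sequence $q = (q_n)$ in~$K$, set
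\[
\hh(q) := \lim_n \frac{h(q_n)}{H_n}, \qquad \|q\|_v := \lim_n |q_n|_v^{1/H_n}.
\]
The sequences with $\hh(q) < \infty$ form a field~$\FF$, which contains~$K$ as the constant sequences.
We have $\big|\log \|q\|_v\big| \le \hh(q)$ for $q \ne 0$, and $2^{1/H_n} \to 1$.
Hence each $\|\cdot\|_v$ is an ultrametric absolute value on~$\FF$ that is trivial on~$K$.
We call $q \in \FF$ \emph{integral} if almost all $q_n$ are $V$-integers; then $\hh(q) = \sum_{v\in V} \log^+ \|q\|_v$.
Multiplication by an element of~$K^\times$ does not change~$\hh$, thus
\begin{equation} \label{e:height}
\hh\Big(\sum_i c_i q_i\Big) \le \#V\, \max_i \hh(q_i) \qquad \mbox{for finite sums with $c_i \in K$ and $q_i$ integral}.
\end{equation}

The formula $\|z\| = \lim_n |z_n|^{1/H_n}$ makes sense for all complex sequences.
Those with $\|z\| < \infty$, taken modulo those with $\|z\| = 0$, form an ultrametric valued field (Robinson's field of asymptotic numbers).
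Let $\Omega$ be its completion.
It contains both $\CC$ and~$\FF$, and $\|\cdot\| = \|\cdot\|_{v_0}$ on~$\FF$.

For a group~$G$ of $V$-units, let $\Gamma_G$ be the group of elements of~$\FF$ with terms in~$G$.
The product formula gives
\begin{equation} \label{e:product}
\prod_{v\in V} \|\gamma\|_v = 1 \qquad \mbox{for all}\ \gamma \in \Gamma_G.
\end{equation}
The ring of \emph{power sums} $R_G$ is the $K$-linear span of~$\Gamma_G$, and $\oR_G$ is its closure in~$\Omega$.
Let $R_G(c)$ be the $K$-linear span of $\{\gamma \in \Gamma_G : \hh(\gamma) \le c\}$; then $R_G(c)\, R_G(c') \subseteq R_G(c+c')$.
Two elements of~$\Gamma_G$ are \emph{proportional} if their quotient is constant.

\begin{lemma} \label{l:subspace}
Let $U \subset \FF$ be a $K$-vector space spanned by finitely many integral elements, and let $\cB_v$ be a basis of~$U$ for each $v \in V$.
Then $\sum_{v\in V} \sum_{y\in\cB_v} \log \|y\|_v \ge 0$.
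\end{lemma}

\begin{proof}
Choose a basis $y_1, \dots, y_N$ of integral elements.
The elements of~$\cB_v$ are the values at $(y_1,\dots,y_N)$ of independent linear forms $L_{v,i}$ over~$K$.
Let $\mathbf{y}_n \in K^N$ be the vector of $n$-th terms of $y_1, \dots, y_N$.
If the sum is negative, then there is $c > 0$ such that $\prod_{v,i} |L_{v,i}(\mathbf{y}_n)|_v < e^{-cH_n}$ for almost all~$n$.
The coordinates of~$\mathbf{y}_n$ have height $O(H_n)$.
By the Subspace Theorem, almost all~$\mathbf{y}_n$ lie in a finite union of proper subspaces, hence in one of them.
This contradicts the independence of $y_1, \dots, y_N$.
\end{proof}

\begin{lemma} \label{l:laurent}
Pairwise non-proportional elements of~$\Gamma_G$ are linearly independent over~$K$.
Every finite subset of~$R_G$ lies in a ring $K[t_1^{\pm1}, \dots, t_r^{\pm1}]$ with $t_i \in \Gamma_G$, where the monomials $t^\mu = t_1^{\mu_1} \cdots t_r^{\mu_r}$, $\mu \in \ZZ^r$, are linearly independent over~$K$.
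\end{lemma}

\begin{proof}
A~shortest relation $\sum_i c_i \gamma_i = 0$ has at least two terms.
For almost all~$n$, it gives a solution of a unit equation without vanishing subsum.
Hence $\gamma_1/\gamma_2$ takes finitely many values and is constant, which proves the first statement.
If a power $\gamma^m$, $m \ge 1$, is constant, then so is~$\gamma$.
Thus $\Gamma_G/G$ is torsion-free, and its finitely generated subgroups are free.
We take for $t_1, \dots, t_r$ representatives of a basis of the subgroup generated by the elements of~$\Gamma_G$ that occur in the given power sums.
\end{proof}

The next two proofs use the following notation.
For a finite non-empty set $\Sigma \subset \ZZ^r$ and a large integer~$M$, let
\begin{equation} \label{e:box}
B = \{-M,\dots,M\}^r, \qquad B' = \{\nu \in \ZZ^r \,:\, \nu + \Sigma \subseteq B\}.
\end{equation}
Then $\#B'/\#B \to 1$ as $M \to \infty$.
The \emph{$v$-order} on~$\ZZ^r$ compares the numbers $\|t^\mu\|_v$ and breaks ties lexicographically.
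It is a total order, invariant under translations.

\begin{proposition} \label{p:lower}
Let $z_1, \dots, z_e \in \FF$ be integral and linearly independent over~$R_G$.
Then there is $c > 0$ such that
\begin{equation} \label{e:lower}
\|f_1 z_1 + \cdots + f_e z_e\| \ge c\, \max_i \|f_i\| \qquad \mbox{for all}\ f_1, \dots, f_e \in \oR_G.
\end{equation}
Moreover, for $c_i \in K^\times$ and pairwise non-proportional $\gamma_i \in \Gamma_G$, we have
\begin{equation} \label{e:gauss}
\|c_1 \gamma_1 + \cdots + c_m \gamma_m\| = \max_i \|\gamma_i\|.
\end{equation}
\end{proposition}

\begin{proof}
By continuity, we can assume that the $f_i$ are in~$R_G$.
Write them as Laurent polynomials by Lemma~\ref{l:laurent}, and let $\Sigma$ be the union of their supports.
Fix $k$ with $f_k \ne 0$, let $\lambda$ be the largest exponent of~$f_k$ in the $v_0$-order, and set $z = \sum_i f_i z_i \ne 0$.

With $B, B'$ as in~\eqref{e:box}, the elements $t^\mu z_i$, $\mu \in B$, $1 \le i \le e$, are integral and form a basis of a $K$-vector space~$U$.
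We use this basis at all places $v \ne v_0$.
At~$v_0$, we replace $t^{\nu+\lambda} z_k$ by $t^\nu z \in U$ for every $\nu \in B'$.
The coefficient of $t^{\nu'+\lambda} z_k$ in $t^\nu z$ is non-zero for $\nu' = \nu$ and zero for $\nu' > \nu$, so we obtain again a basis.
Lemma~\ref{l:subspace} and~\eqref{e:product} give
\[
\#B\, \sum_{v\in V} \sum_{i=1}^e \log \|z_i\|_v + \#B'\, \big(\log \|z\| - \log \|t^\lambda z_k\|\big) \ge 0.
\]
Dividing by $\#B$ and letting $M \to \infty$, we get
\[
\|z\| \ge \|t^\lambda\|\, \|z_k\| \prod_{v\in V} \prod_{i=1}^e \|z_i\|_v^{-1}.
\]
Since $\|f_k\| \le \|t^\lambda\|$ by the ultrametric inequality, this proves~\eqref{e:lower}.
For $e = 1$ and $z_1 = 1$, it gives $\|f_1\| = \|t^\lambda\|$, which is~\eqref{e:gauss}.
\end{proof}

When there is a linear relation over~$R_G$, the same boxes bound its size.

\begin{proposition} \label{p:relation}
Let $z_0, \dots, z_e \in \FF$ be non-zero, integral and linearly dependent over~$R_G$, with $z_1, \dots, z_e$ linearly independent over~$R_G$.
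Then $\sum_{i=0}^e f_i z_i = 0$ for some $f_0, \dots, f_e \in R_G(c)$ with $f_0 \ne 0$, where $c = \sum_{i=0}^e \hh(z_i)$.
\end{proposition}

\begin{proof}
Take a non-zero relation $f = (f_0,\dots,f_e)$ in a Laurent polynomial ring given by Lemma~\ref{l:laurent}; then $f_0 \ne 0$.
This ring has unique factorisation, so we can assume that the $f_i$ have no common factor and that the union~$\Sigma$ of their supports contains~$0$.
If $g$ is another relation over this ring, then $f_0 g = g_0 f$ by the independence of $z_1, \dots, z_e$.
Hence $g = \varphi f$ for a Laurent polynomial~$\varphi$.
The largest and smallest degrees in each variable add under multiplication.
Therefore, all $g_i$ are supported in~$B$ if and only if $\varphi$ is supported in~$B'$.

Let $U$ be the $K$-linear span of the family $t^\mu z_i$, $\mu \in B$, $0 \le i \le e$.
We have just seen that the $t^\nu f$, $\nu \in B'$, form a basis of the space of $K$-linear relations in this family.
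For $v \in V$, let $\lambda_v$ be the largest element of~$\Sigma$ in the $v$-order, and choose $i_v$ such that $t^{\lambda_v}$ occurs in~$f_{i_v}$.
The coefficients of the members $t^{\nu'+\lambda_v} z_{i_v}$, $\nu' \in B'$, in the relations $t^\nu f$, $\nu \in B'$, form an invertible triangular matrix.
Removing these members from the family thus leaves a basis~$\cB_v$ of~$U$.
By Lemma~\ref{l:subspace} and~\eqref{e:product},
\[
\#B\, \sum_{v\in V} \sum_{i=0}^e \log \|z_i\|_v - \#B'\, \sum_{v\in V} \log \|t^{\lambda_v} z_{i_v}\|_v \ge 0.
\]
Let $M \to \infty$.
Since $0 \in \Sigma$, we obtain for each $\mu \in \Sigma$ that
\[
\hh(t^\mu) = \sum_{v\in V} \log^+ \|t^\mu\|_v \le \sum_{v\in V} \log \|t^{\lambda_v}\|_v \le \sum_{v\in V} \sum_{i\ne i_v} \log \|z_i\|_v \le c. \qedhere
\]
\end{proof}

We now express the value of a word by weighted letter counts.
Let the base $\beta \in K$ be a $V$-unit, and let $x$ be a word whose letters are $V$-integers and which is decomposable along a set containing all~$H_n$.
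Let $P_J \in \FF$ be the sequence of values $[u_0 \cdots u_{J-1}]_\beta$ given by~\eqref{e:fact} for $H = H_n$.

\begin{proposition} \label{p:expansion}
In this situation, $P_J \to [x]_\beta$ in~$\Omega$ as $J \to \infty$.
If $\beta \in G$, then there are integral elements $\Delta, q_1, \dots, q_d \in \FF$, with $\hh \le d^2 h(\beta)$ and $0 \ne \Delta \in R_G$, such that
\[
\Delta\, P_J \in \sum_{a=1}^d R_G\, q_a \quad \mbox{for all}\ J, \qquad \Delta\, [x]_\beta \in \sum_{a=1}^d \oR_G\, q_a.
\]
\end{proposition}

\begin{proof}
All words below depend on~$n$, so the formulas define sequences.
Set
\[
\Delta = \prod_{a=1}^d \big(1 - \beta^{-|w_a|}\big), \qquad q_a = [w_a]_\beta \prod_{b\ne a} \big(1 - \beta^{-|w_b|}\big), \qquad s_j = \beta^{-|u_0\cdots u_{j-1}|} \in \Gamma_G.
\]
The $n$-th terms of $\Delta$ and $q_a$ are polynomials in~$\beta^{-1}$ of degree at most $d^2 H_n$, with coefficients in a fixed finite set of $V$-integers.
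This gives the bound on~$\hh$.
As the tail values are bounded, we have $\|[x]_\beta - P_J\| \le \|s_J\| \le |\beta|^{-\rho_J} \to 0$.

For each~$j$, there is an index $a(j)$ such that $u_j$ is a power of $w_{a(j)}$ for almost all~$n$.
Summing a geometric progression gives $\Delta\, [u_j]_\beta = (1 - \beta^{-|u_j|})\, q_{a(j)}$, thus
\[
\Delta\, P_J = \sum_{a=1}^d q_a \sum_{j<J,\ a(j)=a} (s_j - s_{j+1}).
\]
The inner sums lie in~$R_G$, and they converge in~$\Omega$ because $\|s_j\| \to 0$.
\end{proof}

\section{Transcendence and algebraic independence} \label{sec:main}
We begin with a single base.

\begin{theorem} \label{t:one}
Let $\beta$ be a base and $x$ a word over a finite set~$A$ of algebraic numbers.
Assume that $\liminf p_x(n)/n < \infty$ or that $x$ is morphic of exponential growth.
Then the following are equivalent.
\begin{enumerate}
\item[(i)] The number $[x]_\beta$ is algebraic.
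\item[(ii)] For some~$\ell$, the tail value $\xi_j$ depends only on the factor $x_{[j,j+\ell)}$.
\item[(iii)] The set of tail values is finite.
\item[(iv)] The number $[x]_\beta$ lies in $\QQ(\beta, A)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly, (ii) implies~(iii) and (iv) implies~(i).
By~\eqref{e:tail}, an equality $\xi_i = \xi_j$ with $i < j$ gives $(\beta^j - \beta^i)\, \xi_0 \in \QQ(\beta,A)$, so (iii) implies~(iv).

Assume~(i).
Choose $K$ and~$V$ such that $\beta$ is a $V$-unit and $\xi_0$ and the letters are $V$-integers.
Then all $\xi_j$ are $V$-integers.
By Lemma~\ref{l:linear} or~\ref{l:morphic}, we can choose $(H_n)$ such that Proposition~\ref{p:expansion} applies, with $G$ generated by~$\beta$.

We first show that $(|\xi_j|_v)_{j\ge0}$ is bounded for each place~$v$ with $|\beta|_v > 1$.
Let $z_1, \dots, z_e$ be a maximal subfamily of $1, q_1, \dots, q_d$ that is linearly independent over~$R_G$.
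There is a non-zero $D \in R_G$ such that $D, Dq_1, \dots, Dq_d \in \sum_i R_G\, z_i$.
Since $\xi_0 \in K$, we can write
\[
D\, \Delta\, (\xi_0 - P_J) = \sum_{i=1}^e f_{J,i}\, z_i, \qquad f_{J,i} \in R_G.
\]
As $J \to \infty$, the left-hand side tends to~$0$ in~$\Omega$, hence $\|f_{J,i}\| \to 0$ by~\eqref{e:lower}.
For $\gamma \in \Gamma_G$, we have $\|\gamma\|_v = \|\gamma\|^\kappa$ with $\kappa = \log |\beta|_v / \log |\beta| > 0$.
Thus $\|f_{J,i}\|_v \le \|f_{J,i}\|^\kappa$ by~\eqref{e:gauss}, and $\|\xi_0 - P_J\|_v \to 0$.
Fix $J$ with $\|\xi_0 - P_J\|_v < 1$ and $\rho_J > 0$.
The terms of~$P_J$ then provide arbitrarily long partial sums of $\sum_j x_j \beta^{-j-1}$ that tend to~$\xi_0$ in the completion~$K_v$.
This series converges in~$K_v$, so its sum is~$\xi_0$.
By~\eqref{e:tail}, we also have $\xi_j = \sum_{i\ge0} x_{j+i}\, \beta^{-i-1}$ in~$K_v$, which proves the boundedness.

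If $|\beta|_v < 1$, or if $|\beta|_v = 1$ and $v$ is non-archimedean, then boundedness follows directly from~\eqref{e:tail}.
Only the embeddings $\iota: K \to \CC$ with $|\iota(\beta)| = 1$ remain.

Suppose that (ii) fails.
For $\ell \ge 1$, set $y_k = x_{[k,k+\ell)}$, and take $i < j$ with $y_i = y_j$, $\xi_i \ne \xi_j$ and $j$ minimal.
For $k < j$, the value $\xi_k$ depends only on~$y_k$.
In the graph with edges $y_m \to y_{m+1}$, $m+1 < j$, each such~$y_k$ is reached from~$y_0$ in fewer than $p_x(\ell)$ steps.
If $|\iota(\beta)| = 1$, then $|\iota(\xi_m)|$ increases by at most $\max_{a\in A} |\iota(a)|$ along an edge.
Hence $|\iota(\xi_k)| = O(p_x(\ell))$ for $k < j$, and also for $k = j$ by~\eqref{e:tail}.
On the other hand, $y_i = y_j$ implies that $|\xi_i - \xi_j| = O(|\beta|^{-\ell})$.
The product formula for $\xi_i - \xi_j$ yields
\[
1 \le C\, |\beta|^{-\ell}\, p_x(\ell)^C,
\]
with $C$ independent of~$\ell$.
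This is impossible because $\liminf p_x(\ell)/\ell^2 < \infty$.
\end{proof}

For real $\beta > 1$, the \emph{$\beta$-expansion} of $\xi_0 \in [0,1)$ is the word defined by~\eqref{e:tail} and $x_j = \lfloor \beta \xi_j \rfloor$.
It is eventually periodic when the set of tail values is finite.
This gives the following extension of the main theorem of~\cite{AB07a}.

\begin{corollary} \label{c:greedy}
Let $\beta > 1$ be a real algebraic number and $x$ the $\beta$-expansion of an algebraic number in $[0,1)$.
Then $x$ is eventually periodic or $p_x(n)/n \to \infty$.
\end{corollary}

For several bases, we need Gelfond's criterion~\cite{Gel60} in bounded degree.
We recall its proof.

\begin{lemma} \label{l:gelfond}
Let $\xi \in \CC$ and $m \ge 1$.
Suppose that, for all large~$X$, there is a non-zero integer polynomial~$P$ of degree at most~$m$, with coefficients bounded by~$X$, such that $|P(\xi)| \le X^{-3m^2}$.
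Then $\xi$ is algebraic.
\end{lemma}

\begin{proof}
Some non-constant primitive irreducible factor $Q_X$ of~$P$ satisfies $|Q_X(\xi)| \le X^{-3m}$, and its coefficients are $O(X)$.
The resultant of $Q_X$ and $Q_{2X}$ is an integer of size $O\big(X^{2m} (|Q_X(\xi)| + |Q_{2X}(\xi)|)\big)$, so it vanishes for large~$X$.
Then $Q_{2^kX} = \pm Q_X$ for all $k \ge 0$, and $Q_X(\xi) = 0$.
\end{proof}

\begin{theorem} \label{t:several}
Let $\beta, \beta_1, \dots, \beta_k$ be bases such that no positive power of~$\beta$ lies in the multiplicative group generated by $\beta_1, \dots, \beta_k$.
Let $\xi, \eta_1, \dots, \eta_k$ be values of decomposable words in these respective bases.
If $\xi$ is algebraic over $\QQ(\eta_1,\dots,\eta_k)$, then $\xi$ is algebraic over~$\QQ$.
\end{theorem}

\begin{proof}
Write $\sum_{j=0}^N \theta_j\, \xi^j = 0$, where the numbers~$\theta_j$ are not all zero and are integer polynomials in $\eta_1, \dots, \eta_k$ of degree at most~$N$ in each variable.
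Choose $K$ and~$V$ such that all bases are $V$-units and all letters are $V$-integers.
Let $G_1$ be generated by~$\beta$ and $G_2$ by $\beta_1, \dots, \beta_k$.
Then $G = G_1 G_2$ is a direct product.
We abbreviate $R_G, R_{G_1}, R_{G_2}$ by $R, R_1, R_2$, and similarly for $\oR$ and~$\Gamma$.

Let $H_n \to \infty$ be arbitrary.
We construct integer polynomials of bounded degree, with coefficients $e^{O(H_n)}$, that are very small at~$\xi$.
The constants $C_1, C_2, \dots$ may depend on the data fixed above, but not on the sequence~$(H_n)$.

The map $g \mapsto (\log |g|_v)_{v\in V}$ has finite kernel and discrete image on~$G$, so the images of $G_1$ and $G_2$ span real subspaces with trivial intersection.
Since $h(g) = \frac12 \sum_{v\in V} \big|\log |g|_v\big|$, we get
\begin{equation} \label{e:split}
\max\{h(g_1), h(g_2)\} \le C_1\, h(g_1 g_2) \qquad \mbox{for all}\ g_1 \in G_1,\ g_2 \in G_2.
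\end{equation}
Hence $\Gamma$ is the direct product of $\Gamma_1$ and~$\Gamma_2$, and an element of~$\Gamma$ is constant only if both of its components are.
Let $T$ be a set of representatives of $\Gamma_1/G_1$.
By Lemma~\ref{l:laurent} and~\eqref{e:gauss}, each $f \in R$ is in a unique way a finite sum $\sum_{\gamma\in T} \gamma\, \pi_\gamma(f)$ with $\pi_\gamma(f) \in R_2$, and
\begin{equation} \label{e:pi}
\|f\| = \sup_{\gamma\in T} \|\gamma\|\, \|\pi_\gamma(f)\|.
\end{equation}
The maps $\pi_\gamma$ extend continuously to $\oR_2$-linear maps $\oR \to \oR_2$, and \eqref{e:pi} remains true on~$\oR$.
We have $\pi_\gamma(\oR_1) \subseteq K$ because $\pi_\gamma(R_1) \subseteq K$ and $K$ is closed in~$\Omega$.

Apply Proposition~\ref{p:expansion} to~$\xi$, and let $p_a$ run through the monomials of degree~$N$ in $\Delta, q_1, \dots, q_d$.
Do the same for each~$\eta_i$, and let $p'_b$ run through the products of one such monomial for each~$i$.
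We obtain non-zero $\Delta_1, \Delta_2 \in \FF$ such that, for $0 \le j \le N$,
\[
\Delta_1\, \xi^j = \sum_a F_{ja}\, p_a, \qquad \Delta_2\, \theta_j = \sum_b F'_{jb}\, p'_b, \qquad F_{ja} \in \oR_1,\quad F'_{jb} \in \oR_2.
\]
The elements $p_a, p'_b$ are integral with $\hh \le C_2$, and each sum has at most $C_2$ terms.

Let $z_1, \dots, z_e$ be a maximal subfamily of the products $p_a p'_b$ that is linearly independent over~$R$.
Proposition~\ref{p:relation} applies with each of the other non-zero products as~$z_0$.
Let $D \ne 0$ be the product of the resulting coefficients~$f_0$.
As there are at most $C_2^2$ products, we get
\[
D\, p_a\, p'_b = \sum_{s=1}^e A_{abs}\, z_s, \qquad A_{abs} \in R(C_3).
\]
Set $\Phi_{jbs} = \sum_a F_{ja} A_{abs} \in \oR$.
For every family $Y = (Y_{jb})$ in~$\oR_2$, we have
\[
D\, \Delta_1 \sum_{j=0}^N \Big(\sum_b Y_{jb}\, p'_b\Big)\, \xi^j = \sum_{s=1}^e \Big(\sum_{j,b} Y_{jb}\, \Phi_{jbs}\Big)\, z_s.
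\]
By \eqref{e:lower} and~\eqref{e:pi}, this expression vanishes if and only if
\begin{equation} \label{e:system}
\sum_{j,b} Y_{jb}\, \pi_\gamma(\Phi_{jbs}) = 0 \qquad \mbox{for all}\ \gamma \in T,\ 1 \le s \le e.
\end{equation}
In particular, $Y = F'$ solves~\eqref{e:system}.

By~\eqref{e:split}, each $A_{abs}$ is a $K$-linear combination of products $\gamma_1 \gamma_2$ with $\gamma_1 \in \Gamma_1$, $\gamma_2 \in \Gamma_2$ and $\hh(\gamma_2) \le C_1 C_3$.
Since $\pi_\gamma(F_{ja} \gamma_1 \gamma_2) \in K \gamma_2$, all coefficients of the linear system~\eqref{e:system} lie in $R_2(C_1 C_3)$.
The system has at most $(N{+}1)\, C_2$ unknowns.
By Cramer's rule, its space of solutions over~$\Omega$ has a basis of vectors whose entries are $0$, $1$ or minors of the system up to sign, and thus lie in $R_2(C_4)$.
The linear map $Y \mapsto (\sum_b Y_{jb}\, p'_b)_{0\le j\le N}$ does not vanish at~$F'$, so it does not vanish at some vector~$Y$ of this basis.
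Setting $\alpha_j = \sum_b Y_{jb}\, p'_b \in \FF$ and using~\eqref{e:height}, we have
\[
\sum_{j=0}^N \alpha_j\, \xi^j = 0 \ \mbox{in}\ \Omega, \qquad (\alpha_0,\dots,\alpha_N) \ne 0, \qquad \hh(\alpha_j) \le C_5.
\]

For almost all~$n$, the $n$-th terms $\alpha_{j,n}$ are not all zero and have height at most $(C_5{+}1) H_n$.
Their conjugates and a common denominator are then bounded by $e^{C_6 H_n}$.
Multiply the polynomial $\sum_j \alpha_{j,n} Z^j$ by this denominator and take the norm from $K$ to~$\QQ$.
This gives a non-zero polynomial $Q_n \in \ZZ[Z]$ of degree at most $m := N\, [K:\QQ]$, with coefficients bounded by $e^{C_7 H_n}$.
Every factor of the norm has modulus at most $e^{O(H_n)}$ at~$\xi$, and $\|\sum_j \alpha_j \xi^j\| = 0$.
Hence
\begin{equation} \label{e:small}
\lim_n |Q_n(\xi)|^{1/H_n} = 0.
\end{equation}

If $\xi$ were transcendental, then Lemma~\ref{l:gelfond} would give $X_n \to \infty$ such that $|P(\xi)| > X_n^{-3m^2}$ for all non-zero integer polynomials~$P$ of degree at most~$m$ with coefficients bounded by~$X_n$.
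Since $C_7$ does not depend on~$(H_n)$, we can take $H_n = \lfloor (\log X_n)/C_7 \rfloor$, which contradicts~\eqref{e:small}.
\end{proof}

Recall that $\beta_1, \dots, \beta_k$ are \emph{multiplicatively independent} if $\beta_1^{m_1} \cdots \beta_k^{m_k} \ne 1$ for all non-zero $(m_1,\dots,m_k) \in \ZZ^k$.

\begin{corollary} \label{c:independent}
Let $\beta_1, \dots, \beta_k$ be multiplicatively independent bases.
For each~$i$, let $x^{(i)}$ be a word over a finite set~$A_i$ of algebraic numbers that has linear complexity or is morphic of exponential growth.
If $[x^{(i)}]_{\beta_i} \notin \QQ(\beta_i, A_i)$ for all~$i$, then the numbers $[x^{(1)}]_{\beta_1}, \dots, [x^{(k)}]_{\beta_k}$ are algebraically independent.
\end{corollary}

\begin{proof}
Each of the numbers is transcendental by Theorem~\ref{t:one}.
By Lemmas~\ref{l:linear} and~\ref{l:morphic} and Theorem~\ref{t:several}, it is then transcendental over the field generated by the others.
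\end{proof}

Applying this to two expansions of the same number, we obtain the following.

\begin{corollary} \label{c:two}
Let $x$ and $x'$ be the expansions of an irrational number in $(0,1)$ in two multiplicatively independent integer bases.
Then
\[
\limsup_{n\to\infty} \frac{p_x(n) + p_{x'}(n)}{n} = \infty.
\]
\end{corollary}

\section{Proper $S$-adic and dendric words} \label{sec:proper}
Condition~(ii) of Theorem~\ref{t:one} concerns factors of unknown length.
As for balancedness in \cite[Theorem~4.1]{PS22}, properness replaces it by a condition on letters.

Let $\sigma_k: A_{k+1}^* \to A_k^*$, $k \ge 0$, be substitutions, and write $\sigma_{[k,n)} = \sigma_k \circ \cdots \circ \sigma_{n-1}$.
The sequence $(\sigma_k)$ is \emph{left proper} if every~$k$ admits some $n > k$ such that the words $\sigma_{[k,n)}(a)$, $a \in A_n$, have a common first letter.
We say that it \emph{generates}~$x$ if, for each~$n$, some suffix of~$x$ equals $\sigma_{[0,n)}(y^{(n)})$ for an infinite word~$y^{(n)}$ containing all letters of~$A_n$.
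The periodic word $www\cdots$ is denoted by~$w^\infty$.

\begin{theorem} \label{t:proper}
Let $x$ be a word over a finite set of algebraic numbers with $\liminf p_x(n)/n < \infty$, generated by a left proper sequence~$(\sigma_k)$, and let $\beta$ be a base.
Then $[x]_\beta$ is algebraic if and only if, for some~$n$, the value $[\sigma_{[0,n)}(a)^\infty]_\beta$ is the same for all $a \in A_n$.
\end{theorem}

\begin{proof}
For a non-empty word~$w$, the number $[w^\infty]_\beta$ is the fixed point of the contraction $z \mapsto [w]_\beta + \beta^{-|w|} z$, and it is algebraic.
If all the words $\sigma_{[0,n)}(a)$ give the same fixed point, then this point is the value of $\sigma_{[0,n)}(y^{(n)})$.
Hence $[x]_\beta$ is algebraic.

Conversely, let $[x]_\beta$ be algebraic and take~$\ell$ from Theorem~\ref{t:one}.
Suppose that the images of all infinite words under $\sigma_{[0,k)}$ start with~$u$, and that the images of all letters under $\sigma_{[k,n)}$ start with the letter~$c$.
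Then the images of all infinite words under $\sigma_{[0,n)}$ start with the longer word $\sigma_{[0,k)}(c)\, u$.
By left properness, there is thus an~$n$ for which these images have a common prefix of length~$\ell$.
Consequently, the images under $\sigma_{[0,n)}$ of all suffixes of~$y^{(n)}$ have the same value~$\zeta$.
Comparing two consecutive suffixes gives $\zeta = [w]_\beta + \beta^{-|w|} \zeta$ for each $w = \sigma_{[0,n)}(a)$, $a \in A_n$.
\end{proof}

For dendric words, the length~$\ell$ can be reduced to~$0$ without changing the level.
The \emph{extension graph} of a factor~$w$ of~$x$ is the bipartite graph whose left vertices are the letters~$a$ such that $aw$ is a factor, whose right vertices are the letters~$b$ such that $wb$ is a factor, and whose edges are the pairs $(a,b)$ such that $awb$ is a factor.
A~word~$x$ in which every factor occurs infinitely often is \emph{dendric} if all its extension graphs are trees.
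Then $p_x(n) = (p_x(1){-}1)\, n + 1$.
Sturmian words, Arnoux--Rauzy words and codings of regular interval exchanges are dendric; see~\cite{BDD15}.

\begin{theorem} \label{t:dendric}
Let $x$ be a non-constant dendric word over a finite set of algebraic numbers.
Then $[x]_\beta$ is transcendental for every base~$\beta$.
Values of such words in multiplicatively independent bases are algebraically independent.
\end{theorem}

\begin{proof}
Suppose that $[x]_\beta$ is algebraic.
By Theorem~\ref{t:one}, we have $\xi_j = g(x_{[j,j+\ell)})$ for all~$j$, with some function~$g$ and some $\ell \ge 0$, which we choose minimal.
Assume that $\ell \ge 1$, and let $w$ be a factor of length $\ell-1$.
If $awb$ and $awb'$ are factors, then \eqref{e:tail} gives
\[
g(wb) = \beta\, g(aw) - a = g(wb').
\]
Since the extension graph of~$w$ is connected, $g(wb)$ does not depend on~$b$, contrary to the minimality of~$\ell$.
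Thus $\ell = 0$, and $x_j = (\beta{-}1)\, \xi_0$ for all~$j$, a contradiction.
The second statement follows from the first and Corollary~\ref{c:independent}.
\end{proof}

In contrast to~\cite{SS26}, no spectral assumption is made here.
For example, Theorem~\ref{t:dendric} applies to the weakly mixing Arnoux--Rauzy words of~\cite{CFM08}.
On the other hand, aperiodicity and linear complexity alone do not imply transcendence.
If $\beta$ is the golden ratio, then $[100]_\beta = [011]_\beta$, so the image of any Sturmian word under $0 \mapsto 100$, $1 \mapsto 011$ has the algebraic value $[(100)^\infty]_\beta$.

\begin{thebibliography}{KLOSW24}

\bibitem[AB07a]{AB07a}
B.~Adamczewski and Y.~Bugeaud, \emph{On the complexity of algebraic numbers I. Expansions in integer bases}, Ann. of Math. (2) \textbf{165} (2007), 547--565.

\bibitem[AB07b]{AB07b}
B.~Adamczewski and Y.~Bugeaud, \emph{Dynamics for $\beta$-shifts and Diophantine approximation}, Ergodic Theory Dynam. Systems \textbf{27} (2007), 1695--1711.

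\bibitem[AF17]{AF17}
B.~Adamczewski and C.~Faverjon, \emph{M\'ethode de Mahler: relations lin\'eaires, transcendance et applications aux nombres automatiques}, Proc. Lond. Math. Soc. (3) \textbf{115} (2017), 55--90.

\bibitem[AF20]{AF20}
B.~Adamczewski and C.~Faverjon, \emph{Mahler's method in several variables and finite automata}, 2020, arXiv:2012.08283.

\bibitem[AS03]{AS03}
J.-P.~Allouche and J.~Shallit, \emph{Automatic sequences}, Cambridge University Press, 2003.

\bibitem[BCZ03]{BCZ03}
Y.~Bugeaud, P.~Corvaja, and U.~Zannier, \emph{An upper bound for the G.C.D. of $a^n-1$ and $b^n-1$}, Math. Z. \textbf{243} (2003), 79--84.

\bibitem[BDD$^+$15]{BDD15}
V.~Berth\'e, C.~De~Felice, F.~Dolce, J.~Leroy, D.~Perrin, C.~Reutenauer, and G.~Rindone, \emph{Acyclic, connected and tree sets}, Monatsh. Math. \textbf{176} (2015), 521--550.

\bibitem[BG06]{BG06}
E.~Bombieri and W.~Gubler, \emph{Heights in Diophantine geometry}, Cambridge University Press, 2006.

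\bibitem[BK17]{BK17}
Y.~Bugeaud and D.~H.~Kim, \emph{On the expansions of real numbers in two integer bases}, Ann. Inst. Fourier (Grenoble) \textbf{67} (2017), 2225--2235.

\bibitem[BL23]{BL23}
Y.~Bugeaud and M.~Laurent, \emph{Transcendence and continued fraction expansion of values of Hecke--Mahler series}, Acta Arith. \textbf{209} (2023), 59--90.

\bibitem[CFM08]{CFM08}
J.~Cassaigne, S.~Ferenczi, and A.~Messaoudi, \emph{Weak mixing and eigenvalues for Arnoux--Rauzy sequences}, Ann. Inst. Fourier (Grenoble) \textbf{58} (2008), 1983--2005.

\bibitem[CZ05]{CZ05}
P.~Corvaja and U.~Zannier, \emph{$S$-unit points on analytic hypersurfaces}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{38} (2005), 76--92.

\bibitem[FM97]{FM97}
S.~Ferenczi and C.~Mauduit, \emph{Transcendence of numbers with a low complexity expansion}, J. Number Theory \textbf{67} (1997), 146--161.

\bibitem[Fur70]{Fur70}
H.~Furstenberg, \emph{Intersections of Cantor sets and transversality of semigroups}, Problems in analysis, Princeton University Press, 1970, pp.~41--59.

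\bibitem[Gel60]{Gel60}
A.~O.~Gelfond, \emph{Transcendental and algebraic numbers}, Dover, 1960.

\bibitem[KLOSW24]{KLOSW24}
P.~Kebis, F.~Luca, J.~Ouaknine, A.~Scoones, and J.~Worrell, \emph{Transcendence for Pisot morphic words over an algebraic base}, arXiv preprint, 2024.

\bibitem[Lev19]{Lev19}
A.~Levin, \emph{Greatest common divisors and Vojta's conjecture for blowups of algebraic tori}, Invent. Math. \textbf{215} (2019), 493--533.

\bibitem[LOW22]{LOW22}
F.~Luca, J.~Ouaknine, and J.~Worrell, \emph{On the transcendence of a series related to Sturmian words}, arXiv preprint, 2022.

\bibitem[PS22]{PS22}
L.~Poirier and W.~Steiner, \emph{Factor-balanced $S$-adic languages}, arXiv preprint, 2022.

\bibitem[RV97]{RV97}
M.~Ru and P.~Vojta, \emph{Schmidt's subspace theorem with moving targets}, Invent. Math. \textbf{127} (1997), 51--65.

\bibitem[SS26]{SS26}
J.~Seo and W.~Steiner, \emph{Transcendence of dendric beta-expansions with pure discrete spectrum}, 2026, arXiv:2610.00856.

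\end{thebibliography}
\end{document}
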